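\documentclass[12pt,draftcls,onecolumn]{IEEEtran}
\usepackage{amsmath,amsfonts,amssymb}
\usepackage{cite}

\newtheorem{theorem}{Theorem}
\newtheorem{definition}{Definition}
\newtheorem{lemma}{Lemma}
\newtheorem{implication}{Implication}

\newcommand{\set}[1]{\mathcal{#1}}
\newcommand{\net}{\set{N}}
\newcommand{\modes}{\set{M}}
\newcommand{\rules}{\set{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\word}[1]{\mathbf{#1}}
\DeclareMathOperator{\src}{src}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\head}{head}
\DeclareMathOperator{\act}{act}
\DeclareMathOperator{\cl}{cl}

\title{Network Codes and the Undecidability of\\ Sperner Capacity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
  It is a long-standing question whether an algorithm can compare a
  zero-error capacity with a given number. The question concerns the
  Shannon capacity of a graph and its directed extension, the Sperner
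  capacity. The latter also governs zero-error transmission over
  compound channels, and is a special case of the mismatch capacity.
  This paper settles the question for Sperner capacity, by means of a
  duality with network codes. Given a finitely presented group and a
  word, we construct a network coding problem with three sources and
  six variables, and from it a finite digraph. If the word has
  infinite order, the network has a linear solution, and the Sperner
  capacity is exactly $6$. If the word is trivial, a derivation of
  this fact is converted into a code that does better. Deciding whether
  the Sperner capacity of a digraph exceeds $6$ is therefore
  equivalent to the halting problem. Undecidability follows for the
  zero-error capacity of a compound of two noiseless channels, and for
  the mismatch capacity of a discrete memoryless channel. The
  undirected case is not settled here.
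\end{abstract}

\section{Introduction}

The zero-error capacity of a channel depends only on which pairs of
inputs can be confused. Shannon \cite{Shannon} expressed it as the
growth rate of the independence number in powers of a graph. Each power
gives a lower bound, and upper bounds come from the theta function of
Lov\'asz \cite{Lovasz} and the rank method of Haemers \cite{Haemers}.
No procedure is known that brings the two sides together. Alon and
Lubetzky \cite{AlonLubetzky} showed that the lower bounds can stay flat
for arbitrarily long and then jump. Whether it is decidable that the
capacity exceeds a given value is a well-known open problem.

Confusion need not be symmetric. Allowing it a direction leads to the
\emph{Sperner capacity} of a digraph, introduced by Gargano, K\"orner
and Vaccaro \cite{GKV92,GKV94}, who used it to solve several problems
in extremal set theory. The rank method applies to it
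\cite{Calderbank,Blokhuis,Alon}. Sperner capacity gives the zero-error
capacity of a compound channel whose state is known to neither terminal
\cite{NayakRose}. It is also an instance of the capacity under a
prescribed decoding metric \cite{CsiszarNarayan}, whose determination
is itself a major open problem \cite{Scarlett}. We know of no earlier
undecidability result for any of these three capacities on finite,
exactly specified inputs. The negative results of Boche and Deppe
\cite{BocheDeppe} concern channels with computable real entries, where
the support of the channel cannot be read off from the input.

Much more is known for networks. Li \cite{Li} proved that network
coding is undecidable. K\"uhne and Yashfe \cite{KuhneYashfe} and Yashfe
\cite{Yashfe} obtained undecidability for entropic and almost entropic
matroids, and unconditional information inequalities have recently been
added to the list \cite{Bag}. These results rest on many random
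variables, over alphabets of unbounded size, which can be constrained
jointly. A code for a digraph has a fixed alphabet and is constrained
only in pairs.

Our approach comes from Chan and Grant \cite{ChanGrant}. They built a
coding problem that can be solved with no slack exactly when a
prescribed algebraic object exists, such as a family of subspaces with
a given rank function. The topology of their network is fixed, and the
object enters only through parameters. We apply this idea with a linear
network code as the object, and a point-to-point problem as the test.
Here too the variables of the network are fixed. A group presentation
enters only through a list of \emph{modes} in which the network must
operate.

The main result is Theorem \ref{thm:duality}, a duality between the
word problem, linear solvability of this network, and Sperner capacity.
One direction, Theorem \ref{thm:upper}, is a rank bound. The other,
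Theorem \ref{thm:lower}, shows that a functional-dependence argument
\emph{against} solvability, carried out in a power of the network, is
itself a good code for the digraph. It follows that no algorithm decides
whether a Sperner capacity exceeds $6$.

Several ingredients are borrowed. The rank bound is that of
\cite{Haemers,Calderbank,Blokhuis}, with dimension measured by a trace
as in \cite{GaoGriblingLi}. Encoding group relations by triangles of
linear forms goes back to Dowling \cite{Dowling} and is the basis of
\cite{KuhneYashfe,Yashfe}. Reading a closure process as a triangular
matrix is standard in bootstrap percolation \cite{BBMR}. Our use of
many copies of each source resembles the inflation technique
\cite{Inflation}. What is new is the digraph of Section
\ref{sec:construction}, and the placement of a van Kampen diagram in
its powers.

We stress two limitations. The digraphs are not symmetric, so the
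question for Shannon capacity remains open. Also, the result concerns
exact comparison with a threshold, and does not exclude approximation
algorithms.

Section \ref{sec:capacity} recalls Sperner capacity and two known
lemmas. Section \ref{sec:networks} defines networks with modes, their
linear solutions and their powers. Section \ref{sec:duality} proves
Theorems \ref{thm:upper}--\ref{thm:duality}, and Section
\ref{sec:implications} draws the consequences. The diagram used in
Theorem \ref{thm:duality} is built in the Appendix.

\emph{Notation:} Boldface letters denote words, so that
$\word{e}=(e_1,\dots,e_k)$. The unit vector with index $e$ is
$\delta_e$. Logarithms are to base $2$.

\section{Digraphs, Codes and Capacity}\label{sec:capacity}

A \emph{digraph} $D$ is a finite set $V$ with a reflexive relation
$\to$. We read $u\to v$ as saying that $v$ may be mistaken for $u$.
For words in $V^k$, write $\word{u}\to\word{v}$ if $u_i\to v_i$ for
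every $i$.

\begin{definition}[Sperner capacity]
  A \emph{code} of length $k$ is a subset of $V^k$ in which
  $\word{u}\to\word{v}$ holds only when $\word{u}=\word{v}$. Let
  $\alpha_k(D)$ be the largest size of such a code. The \emph{Sperner
    capacity} of $D$ is
  \begin{equation*}
    \Sigma(D)=\sup_k \alpha_k(D)^{1/k}.
  \end{equation*}
\end{definition}

Products of codes are codes, so the supremum is also a limit. For a
symmetric relation, $\Sigma(D)$ is the Shannon capacity. The convention
of \cite{GKV92,GKV94} uses the complementary relation and takes a
logarithm, which makes no difference to what follows.

To bound the capacity from below, it is enough to separate each pair of
words in one direction. This is well known (see \cite{Alon}).

\begin{lemma}\label{lem:acyclic}
  Let $\word{q}^1,\dots,\word{q}^N\in V^k$ satisfy
  $\word{q}^a\not\to\word{q}^b$ whenever $a<b$. Then
  $\Sigma(D)^k\ge N$.
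\end{lemma}
\begin{IEEEproof}
  At least $N^m/(mN)$ of the sequences in $\{1,\dots,N\}^m$ have a
  common sum. If $(a_j)$ and $(b_j)$ are two different such sequences,
  then $a_j<b_j$ for some $j$. Hence
  $\word{q}^{a_1}\cdots\word{q}^{a_m}\not\to
  \word{q}^{b_1}\cdots\word{q}^{b_m}$. These concatenations therefore
  form a code of length $km$. Let $m\to\infty$.
\end{IEEEproof}

For the upper bound we need linear algebra over a group $\Gamma$ which
may be infinite. The group algebra $\C[\Gamma]$ acts on
$\ell^2(\Gamma)$ by left convolution. Call an element \emph{regular} if
it acts injectively. The elements $\pm g$, $g\in\Gamma$, are regular.
So is $1-g$ when $g$ has infinite order, because a function killed by
$1-g$ is constant on the infinite cosets $\langle g\rangle h$, and so
vanishes if it is square summable.

A tensor product of $k$ regular elements is regular in
$\C[\Gamma]^{\otimes k}=\C[\Gamma^k]$. Indeed, it is a composition of
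operators acting on one factor each, and each of these is a direct sum
of copies of an injective operator. The next lemma is a basic property
of von Neumann dimension \cite{Luck}.

\begin{lemma}\label{lem:dimension}
  Let $\Lambda$ be a group and $C$ an $n\times m$ matrix over
  $\C[\Lambda]$. If $C:\ell^2(\Lambda)^m\to\ell^2(\Lambda)^n$ is
  injective, then $m\le n$.
\end{lemma}
\begin{IEEEproof}
  In the polar decomposition $C=U|C|$, the operator $U$ is an isometry.
  It commutes with right translations, since $C$ does. Let
  $\varepsilon_{j,g}$ be the unit vector at $g$ in the $j$th summand.
  Then
  \begin{equation*}
    m=\sum_{i,j,g}
    |\langle U\varepsilon_{j,1},\varepsilon_{i,g}\rangle|^2
    =\sum_{i,j,g}
    |\langle \varepsilon_{j,g^{-1}},U^*\varepsilon_{i,1}\rangle|^2
    =\sum_{i=1}^n\|U^*\varepsilon_{i,1}\|^2\le n .
  \end{equation*}
\end{IEEEproof}

\section{Networks, Solutions and Powers}\label{sec:networks}

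We describe a network coding problem by its variables and the
functional dependences that they must satisfy. All sources and links
have unit size.

\begin{definition}[Network]
  A \emph{network} $\net$ consists of the following finite data.
  \begin{enumerate}
  \item A set $E$ of \emph{variables} and a subset $X\subseteq E$ of
    \emph{sources}. Each variable $e$ has a set $\src(e)\subseteq X$ of
    sources on which it may depend, and $\src(x)=\{x\}$ for $x\in X$.
  \item A nonempty set $\modes$ of \emph{modes}.
  \item A set $\rules$ of \emph{rules}. Each rule $\rho$ has a support
    $\supp(\rho)\subseteq E$, a head $\head(\rho)\in\supp(\rho)$, and a
    set $\act(\rho)\subseteq\modes$ of modes in which it is active.
  \end{enumerate}
\end{definition}

A rule demands that its head be determined by the rest of its support.
With a single mode this is the usual description of a multicast
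problem, with one rule for each link and one for each demand. With
several modes, the variables may change from one mode to another, but a
rule must use the same local code wherever it is active.

\begin{definition}[Linear solution]\label{def:solution}
  A \emph{linear solution} of $\net$ over a group $\Gamma$ consists of
  vectors $L^\mu_e=(L^\mu_{e,x})_{x\in X}$ for $\mu\in\modes$, $e\in E$,
  and $z_\rho=(z_{\rho,e})_{e\in E}$ for $\rho\in\rules$, with entries
  in $\C[\Gamma]$, such that
  \begin{enumerate}
  \item $L^\mu_e$ vanishes outside $\src(e)$, and $L^\mu_x=\delta_x$
    for $x\in X$;
  \item $z_\rho$ vanishes outside $\supp(\rho)$, and
    $z_{\rho,\head(\rho)}$ is regular;
  \item $\sum_{e}z_{\rho,e}L^\mu_e=0$ whenever $\mu\in\act(\rho)$.
  \end{enumerate}
\end{definition}

The simplest obstruction to solvability is that too few variables
determine all the sources. We shall look for this obstruction in the
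Cartesian powers of the network.

\begin{definition}[Deficient network]\label{def:deficient}
  A \emph{schedule} of length $k$ is a map
  $\sigma=(\sigma_1,\dots,\sigma_k):X^k\to\modes^k$. Given a schedule,
  a rule $\rho$ \emph{applies} to $\word{e}\in E^k$ in coordinate $i$
  if $\head(\rho)=e_i$ and
  \begin{equation}\label{eq:applies}
    \sigma_i(\word{x})\in\act(\rho)\quad\text{for all }\word{x}\in X^k
    \text{ such that } x_j\in\src(e_j)\text{ for all }j\ne i.
  \end{equation}
  The \emph{premises} of this application are the words obtained from
  $\word{e}$ by replacing $e_i$ with another member of $\supp(\rho)$.
  The \emph{closure} $\cl(T)$ of $T\subseteq E^k$ is obtained from $T$
  by repeatedly adding a word to which some rule applies with all its
  premises already present.

  The network is \emph{deficient} if, for some $k$ and some schedule,
  there is a set $T$ with
  \begin{equation*}
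    |T|<|X|^k\quad\text{and}\quad\cl(T)=E^k .
  \end{equation*}
\end{definition}

\section{Network Codes, Sperner Capacity and Duality}\label{sec:duality}

We now attach a digraph to every network, and prove three statements
about it. The first is Theorem \ref{thm:upper}.
\begin{quote}
  \emph{If the network has a linear solution, the capacity equals the
    number of variables.}
\end{quote}
The second is Theorem \ref{thm:lower}.
\begin{quote}
  \emph{If the network is deficient, the capacity is strictly larger.}
\end{quote}
The third, Theorem \ref{thm:duality}, concerns a particular family of
networks with six variables.
\begin{quote}
  \emph{Exactly one of these cases occurs, and the word problem
    determines which.}
\end{quote}

\subsection{Constructing digraphs}\label{sec:construction}

The vertex set of $D(\net)$ is the disjoint union
\begin{equation*}
  V=E\;\cup\;\rules\;\cup\;(X\times\modes).
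\end{equation*}
Extend heads and supports to all vertices by setting $\head(e)=e$,
$\supp(e)=\{e\}$ for $e\in E$, and $\head(x,\mu)=x$,
$\supp(x,\mu)=\{x\}$. The relation is defined as follows.
{\renewcommand{\theenumi}{A\arabic{enumi}}
\begin{enumerate}
\item\label{arc1} If $v\in E\cup\rules$, then $u\to v$ if and only if
  $\head(v)\in\supp(u)$.
\item\label{arc2} If $v=(x,\mu)$ and $u\notin\rules$, then $u\to v$ if
  and only if $x\in\src(\head(u))$.
\item\label{arc3} If $v=(x,\mu)$ and $u\in\rules$, then $u\to v$ if and
  only if $\mu\notin\act(u)$.
\end{enumerate}}
This relation is reflexive. By \ref{arc1}, the set $E$ is a code of
length one, so that
\begin{equation}\label{eq:trivial}
  \Sigma(D(\net))\ge\alpha_1(D(\net))\ge|E|.
\end{equation}

\subsection{Linear solutions and the upper bound}

\begin{theorem}\label{thm:upper}
  If $\net$ has a linear solution over some group $\Gamma$, then
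  $\Sigma(D(\net))=|E|$.
\end{theorem}
\begin{IEEEproof}
  Give each vertex $v$ a row $R(v)$ and a column $C(v)$ in
  $\C[\Gamma]^E$:
  \begin{align*}
    R(e)&=\delta_e, & R(\rho)&=z_\rho, & R(x,\mu)&=\delta_x,\\
    C(e)&=\delta_e, & C(\rho)&=\delta_{\head(\rho)}, &
    C(x,\mu)&=(L^\mu_{e,x})_{e\in E}.
  \end{align*}
  Put $M(u,v)=\sum_e R(u)_e\,C(v)_e$. The diagonal entry $M(v,v)$ is
  $z_{v,\head(v)}$ if $v$ is a rule, and $1$ otherwise. It is therefore
  regular.

  Suppose that $u\not\to v$. In case \ref{arc1},
  $M(u,v)=R(u)_{\head(v)}$, which is zero because $R(u)$ vanishes
  outside $\supp(u)$. In case \ref{arc2},
  $M(u,v)=L^\mu_{\head(u),x}=0$. In case \ref{arc3},
  $M(u,v)=\sum_e z_{u,e}L^\mu_{e,x}=0$, since $u$ is active in mode
  $\mu$.

  Now let $\set{C}\subseteq V^k$ be a code, and form the
  $\set{C}\times\set{C}$ matrix over $\C[\Gamma^k]$ with entries
  \begin{equation*}
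    \bigotimes_{i=1}^k M(u_i,v_i)
    =\sum_{\word{e}\in E^k}
    \Bigl(\bigotimes_{i=1}^k R(u_i)_{e_i}\Bigr)
    \Bigl(\bigotimes_{i=1}^k C(v_i)_{e_i}\Bigr).
  \end{equation*}
  The left side shows that this matrix is diagonal with regular
  diagonal entries, and hence injective. The right side writes it as a
  product whose right-hand factor is an $E^k\times\set{C}$ matrix. That
  factor is injective as well, so $|\set{C}|\le|E|^k$ by Lemma
  \ref{lem:dimension}. Together with \eqref{eq:trivial} this proves the
  theorem.
\end{IEEEproof}

\subsection{Deficiency and the lower bound}

\begin{theorem}\label{thm:lower}
  If $\net$ is deficient, then $\Sigma(D(\net))>|E|$.
\end{theorem}
\begin{IEEEproof}
  Take $k$, $\sigma$ and $T$ as in Definition \ref{def:deficient}. List
  the $n=|E|^k-|T|$ words outside $T$ as
  $\word{e}^1,\dots,\word{e}^n$, in the order in which they are added.
  If $\word{e}^a$ is added by applying $\rho$ in coordinate $i$, let
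  $\word{q}^a\in V^k$ be $\word{e}^a$ with its $i$th letter replaced by
  the vertex $\rho$. For $\word{x}\in X^k$ put
  \begin{equation*}
    \hat{\word{x}}=\bigl((x_1,\sigma_1(\word{x})),\dots,
    (x_k,\sigma_k(\word{x}))\bigr).
  \end{equation*}
  Consider the list $\word{q}^1,\dots,\word{q}^n$, followed by the
  words $\hat{\word{x}}$ in any order. We check the hypothesis of Lemma
  \ref{lem:acyclic}.

  Suppose that $\word{q}^a\to\word{q}^b$. By \ref{arc1},
  $e^b_j\in\supp(q^a_j)$ for every $j$. Thus $\word{e}^b$ is either
  $\word{e}^a$ or one of its premises. The premises lie in
  $T\cup\{\word{e}^1,\dots,\word{e}^{a-1}\}$, so $b\le a$.

  Suppose that $\word{q}^a\to\hat{\word{x}}$, with $\rho$ in coordinate
  $i$ of $\word{q}^a$. By \ref{arc2}, $x_j\in\src(e^a_j)$ for all
  $j\neq i$. By \ref{arc3}, $\sigma_i(\word{x})\notin\act(\rho)$. This
  contradicts \eqref{eq:applies}.

  Finally, $\hat{\word{x}}\to\hat{\word{x}}'$ forces
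  $\word{x}=\word{x}'$, by \ref{arc2}. Lemma \ref{lem:acyclic} now gives
  \begin{equation*}
    \Sigma(D(\net))^k\ge|E|^k-|T|+|X|^k>|E|^k .
  \end{equation*}
\end{IEEEproof}

\subsection{Duality: the word problem and Sperner capacity}

Let $\Gamma$ be given by a finite presentation, and let $w$ be a
nonempty word in the generators and their inverses. We first rewrite
the presentation using only relations of the form $ab=c$.

Add the words $gg^{-1}$ and $g^{-1}g$ to the relators, for every
generator $g$. Then $\Gamma$ is the monoid obtained by setting all
relators equal to the empty word. Let $S$ contain one letter $[p]$ for
each prefix $p$ of a relator or of $w$. Write $1$ for the letter of the
empty prefix and $s=[w]$, so that $s$ and $1$ are different letters.
Every generator and inverse generator is a prefix. Let
$\Delta\subseteq S^3$ consist of the triples
\begin{itemize}
\item $([p],[g],[pg])$, for each prefix $pg$ with last symbol $g$;
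\item $([r],1,1)$, for each relator $r$;
\item $(a,1,a)$ and $(1,a,a)$, for each $a\in S$.
\end{itemize}
For $a=[p]$, let $\bar a\in\Gamma$ be the element represented by $p$.
Then $\bar a\bar b=\bar c$ for all $(a,b,c)\in\Delta$.

\begin{lemma}\label{lem:rewrite}
  If $w=1$ in $\Gamma$, then the one-letter word $s$ can be turned into
  the one-letter word $1$ by finitely many replacements $c\mapsto ab$
  or $ab\mapsto c$ with $(a,b,c)\in\Delta$.
\end{lemma}
\begin{IEEEproof}
  The semigroup with generators $S$ and relations $ab=c$ has identity
  $1$. The monoid homomorphism defined on words by $g\mapsto[g]$ sends
  each prefix $p$ to $[p]$. It sends each relator $r$ to
  $[r]=[r]\,1=1$, and so factors through $\Gamma$. Hence $s=1$ in this
  semigroup, which is the assertion.
\end{IEEEproof}

The network $\net_w$ has sources $X=\{x_1,x_2,x_3\}$ and variables
\begin{equation*}
  E=\{x_1,x_2,x_3,y_{12},y_{23},y_{13}\},\qquad
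  \src(y_{ij})=\{x_i,x_j\}.
\end{equation*}
Its modes are all triples $\mu=(\mu_{12},\mu_{23},\mu_{13})\in S^3$.
There are three types of rules.
\begin{itemize}
\item \emph{Type 1.} For each $i<j$ and $a\in S$, three rules with
  support $\{x_i,x_j,y_{ij}\}$, one for each choice of head. They are
  active in the modes with $\mu_{ij}=a$.
\item \emph{Type 2.} For each $\mu\in\Delta$, three rules with support
  $\{y_{12},y_{23},y_{13}\}$, one for each choice of head. They are
  active only in the mode $\mu$.
\item \emph{Type 3.} One rule with support
  $\{y_{12},y_{23},y_{13},x_3\}$ and head $x_3$. It is active only in
  the mode $(1,s,1)$.
\end{itemize}
Let $D_w=D(\net_w)$. This digraph can be computed from the presentation
and $w$.

\begin{theorem}\label{thm:duality}
  Suppose that $w$ is either trivial or of infinite order in $\Gamma$.
  Then the following are equivalent.
  \begin{enumerate}
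  \item $w\ne1$ in $\Gamma$.
  \item $\net_w$ has a linear solution.
  \item $\Sigma(D_w)=6$.
  \item $\net_w$ is not deficient.
  \end{enumerate}
\end{theorem}

Theorems \ref{thm:upper} and \ref{thm:lower} give the implications from
2) to 3) and from 3) to 4). We prove the remaining two in turn.

\begin{IEEEproof}[Proof that 1) implies 2)]
  Take coefficients in $\C[\Gamma]$, and put
  \begin{equation*}
    L^\mu_{x_i}=\delta_{x_i},\qquad
    L^\mu_{y_{ij}}=\delta_{x_i}-\bar\mu_{ij}\,\delta_{x_j}.
  \end{equation*}
  Whenever $\mu_{ij}=a$, we have
  $L^\mu_{y_{ij}}-L^\mu_{x_i}+\bar aL^\mu_{x_j}=0$. The three
  coefficients are regular and depend only on $a$, so they serve for
  the type 1 rules. In a mode $\mu=(a,b,c)$,
  \begin{equation*}
    L^\mu_{y_{12}}+\bar a L^\mu_{y_{23}}-L^\mu_{y_{13}}
    =(\bar c-\bar a\bar b)\,L^\mu_{x_3}.
  \end{equation*}
  If $\mu\in\Delta$, the right side is zero, which gives the type 2
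  rules. If $\mu=(1,s,1)$, the coefficient on the right is $1-\bar s$.
  It is regular because $w$ has infinite order, which gives the type 3
  rule.
\end{IEEEproof}

For the last implication we assume that $w=1$ and show that $\net_w$ is
deficient. The derivation in Lemma \ref{lem:rewrite} is first drawn as
a graph, whose nodes have colours $1,2,3$ and whose edges join nodes of
different colours. An edge $uv$, written with the smaller colour first,
has a label $\lambda(u,v)\in S$. A triangle with nodes $u_1,u_2,u_3$ of
colours $1,2,3$ then has the label
\begin{equation*}
  \lambda(u_1,u_2,u_3)=
  \bigl(\lambda(u_1,u_2),\lambda(u_2,u_3),\lambda(u_1,u_3)\bigr).
\end{equation*}

\begin{lemma}\label{lem:diagram}
  If $w=1$ in $\Gamma$, there is a finite simple graph $H$, coloured
  and labelled in this way, and a spanning tree $Q$ of $H$, with the
  following properties.
  \begin{enumerate}
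  \item All edges of $H$ are obtained from those of $Q$ by repeatedly
    adding the third edge of a triangle that has its label in $\Delta$
    and two edges already present.
  \item Some triangle of $H$ has label $(1,s,1)$.
  \end{enumerate}
\end{lemma}

This is proved in the Appendix. We now place $H$ in a power of the
network. Choose $\ell\ge1$ such that $t=3^\ell$ is at least the number
of nodes of $H$, and let $k=1+3\ell$. Call the first coordinate
\emph{main} and the others \emph{auxiliary}. Divide the auxiliary
coordinates into three blocks of length $\ell$, and write a word as
$(e;\word{q})=(e;\word{q}_1,\word{q}_2,\word{q}_3)$.

Take three copies of $X^\ell$, one for each colour, and call their $3t$
elements \emph{nodes}. Identify the nodes of $H$ with distinct nodes of
the same colours. Extend $\lambda$ to all pairs of nodes of different
colours, using the label $1$ for pairs that are not edges of $H$. A word
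$\word{p}\in X^{3\ell}$ is then a triple of nodes, one of each colour.
Define the schedule at $(x;\word{p})$ to be
$\lambda(\word{p}_1,\word{p}_2,\word{p}_3)$ in the main coordinate, and
$(1,1,1)$ in every auxiliary coordinate.

With this schedule, the type 1 rules with $a=1$ satisfy
\eqref{eq:applies} in every auxiliary coordinate. Under these rules,
each of the sets $X$ and $X'=\{x_1,y_{12},y_{13}\}$ generates $E$. We
record the consequence.
\begin{quote}
  $(*)$ If a closure contains a product set whose factor in some
  auxiliary coordinate is $X$ or $X'$, then it contains the product set
  with that factor enlarged to $E$.
\end{quote}
For $i=1,2,3$, let $B_i$ be the product set with factor $\{x_i\}$ in
the main coordinate, $X$ throughout block $i$, and $X'$ throughout the
other two blocks. Let $T_0$ consist of the words of
$B_1\cup B_2\cup B_3$ in which $y_{12}$ or $y_{13}$ occurs. Each $B_i$
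has $t^3$ words, of which $t$ contain neither letter. Hence
\begin{equation}\label{eq:T0}
  |T_0|=3t^3-3t .
\end{equation}
The purpose of $T_0$ is to make $x_i$ depend only on block $i$, and
$y_{ij}$ only on blocks $i$ and $j$.

\begin{lemma}\label{lem:transport}
  Let $T\supseteq T_0$ and $\word{p},\word{p}'\in X^{3\ell}$. Suppose
  that either $e=x_i$ and $\word{p},\word{p}'$ agree on block $i$, or
  $e=y_{ij}$ and they agree on blocks $i$ and $j$. Then
  $(e;\word{p})\in\cl(T)$ if and only if $(e;\word{p}')\in\cl(T)$.
\end{lemma}
\begin{IEEEproof}
  It suffices to treat words that differ in a single coordinate, where
  one has $x_1$ and the other has $x_n$, $n\in\{2,3\}$. Let $\word{q}$
  be the word with $y_{1n}$ in this coordinate, agreeing with
  $\word{p}$ elsewhere.

  The coordinate lies outside block $i$. The words of $B_i$ with
  $y_{1n}$ in this coordinate form a product set contained in $T_0$. By
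  $(*)$, applied to the other auxiliary coordinates,
  $(x_i;\word{q})\in\cl(T)$.

  If $e=y_{ij}$, then $(x_j;\word{q})\in\cl(T)$ for the same reason.
  Consider the type 1 rule with head $y_{ij}$ and letter
  $a=\lambda(\word{p}_i,\word{p}_j)$, in the main coordinate of
  $(y_{ij};\word{q})$. The source words in \eqref{eq:applies} are those
  with auxiliary part $\word{p}$ or $\word{p}'$, and all of their main
  modes have $\mu_{ij}=a$. So the rule applies, and
  $(y_{ij};\word{q})\in\cl(T)$.

  In both cases $(e;\word{q})\in\cl(T)$. The type 1 rules with support
  $\{x_1,x_n,y_{1n}\}$ and $a=1$, in the coordinate under discussion,
  now give each of $(e;\word{p})$ and $(e;\word{p}')$ from the other.
\end{IEEEproof}

\begin{IEEEproof}[Proof that 4) implies 1)]
  Assume that $w=1$, and use the schedule above. A word
  $(x_i;\word{p})$ with $\word{p}\in X^{3\ell}$ is said to
  \emph{represent} the node $\word{p}_i$. A word $(y_{ij};\word{p})$
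  represents the pair of nodes $(\word{p}_i,\word{p}_j)$.

  Let $T$ consist of $T_0$, one representative of each edge of $Q$, and
  one representative of each node outside $H$. The tree $Q$ has one
  edge fewer than $H$ has nodes. By \eqref{eq:T0},
  \begin{equation*}
    |T|\le(3t^3-3t)+(3t-1)=3^k-1<|X|^k .
  \end{equation*}

  Call a node or pair \emph{known} if one of its representatives lies
  in $\cl(T)$. By Lemma \ref{lem:transport}, all of them then do. For
  $\word{p}\in X^{3\ell}$, condition \eqref{eq:applies} in the main
  coordinate of $(e;\word{p})$ involves only the mode
  $\lambda(\word{p}_1,\word{p}_2,\word{p}_3)$. Choosing $\word{p}$ to
  contain the nodes concerned, the three types of rules give the
  following.
  {\renewcommand{\theenumi}{K\arabic{enumi}}
  \begin{enumerate}
  \item\label{k1} For nodes $u,v$ of different colours, if two of $u$,
    $v$ and the pair $uv$ are known, then so is the third.
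  \item\label{k2} If a triangle has its label in $\Delta$ and two of
    its edges are known, then so is the third.
  \item\label{k3} If a triangle has label $(1,s,1)$ and its three edges
    are known, then so is its node of colour $3$.
  \end{enumerate}}
  The edges of $Q$ are known. By \ref{k2} and Lemma \ref{lem:diagram},
  so are all edges of $H$. By \ref{k3}, some node of $H$ is known.
  Applying \ref{k1} along $Q$, every node of $H$ is known. The nodes
  outside $H$ are known by the choice of $T$, and then all pairs are
  known by \ref{k1}. Thus $\cl(T)$ contains $E\times X^{3\ell}$, and
  $\cl(T)=E^k$ by $(*)$. The network is deficient.
\end{IEEEproof}

\section{Implications}\label{sec:implications}

Section \ref{sec:undecidable} applies Theorem \ref{thm:duality} to
Sperner capacity itself. Section \ref{sec:channels} transfers the
conclusion to two channel coding problems.

\subsection{Deciding Sperner capacity}\label{sec:undecidable}

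We use the Novikov--Boone theorem in the following form
\cite[Ch.~12]{Rotman}. There is a finitely presented group $G$ such
that the halting problem is many-one reducible to the set of words that
represent the identity of $G$.

\begin{implication}[Undecidability]\label{imp:undecidable}
  The set of digraphs $D$ with $\Sigma(D)>6$ is recursively enumerable
  and many-one complete. In particular, it is undecidable. It is also
  undecidable whether $\Sigma(D)=\alpha_1(D)$.
\end{implication}
\begin{IEEEproof}
  We have $\Sigma(D)>6$ if and only if $\alpha_k(D)>6^k$ for some $k$.
  The set is therefore recursively enumerable.

  Let $\Gamma$ be the free product of $G$ with an infinite cyclic group
  $\langle\tau\rangle$. Given a word $v$ in the generators of $G$, put
  $w=v\tau v^{-1}\tau^{-1}$. If $v=1$ in $G$, then $w=1$. Otherwise $w$
  is cyclically reduced of length four in the free product, and so has
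  infinite order. By Theorem \ref{thm:duality} and \eqref{eq:trivial},
  \begin{equation*}
    v=1\text{ in }G\iff\Sigma(D_w)>6 .
  \end{equation*}

  For the last claim, compute $\alpha_1(D_w)$. If it exceeds $6$, then
  $v=1$. If it equals $6$, then $v=1$ if and only if
  $\Sigma(D_w)\ne\alpha_1(D_w)$.
\end{IEEEproof}

The jumps found in \cite{AlonLubetzky} occur late, but in graphs whose
size can be computed from the position of the jump. For digraphs, the
position of the first jump outgrows every computable function of the
size.

\begin{implication}[Block length]
  For every computable function $f$, there is a digraph $D$ with $n$
  vertices, for some $n$, such that $\Sigma(D)>6$ but
  $\alpha_k(D)\le6^k$ for all $k\le f(n)$.
\end{implication}
\begin{IEEEproof}
  Otherwise a search through the first $f(n)$ powers would decide
  whether $\Sigma(D)>6$.
\end{IEEEproof}

\begin{implication}[Incompleteness of upper bounds]
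  Let $\set{P}$ be a recursively enumerable set of digraphs, each with
  $\Sigma\le6$. Then some digraph with $\Sigma=\alpha_1=6$ lies outside
  $\set{P}$.
\end{implication}
\begin{IEEEproof}
  Otherwise $\set{P}$ would contain $D_w$ exactly when $v\ne1$, in the
  notation above. The word problem of $G$ would then be decidable.
\end{IEEEproof}

For example, $\set{P}$ may consist of the digraphs for which a rank
bound with matrix blocks over some finite field, as in \cite{BukhCox},
gives the value $6$. It may also consist of those for which
$\Sigma\le6$ is provable in a given sound, recursively axiomatized
theory.

\subsection{Compound and mismatched channels}\label{sec:channels}

Both reductions below are known \cite{NayakRose,CsiszarNarayan}. We
include the short arguments. Call a channel \emph{noiseless} if its
output determines its input.

\begin{implication}[Zero-error capacity of compound channels]
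  Consider two noiseless channels with common finite alphabets. One of
  them is used for the whole block, and neither terminal is told which.
  It is undecidable whether the zero-error capacity of this compound
  channel exceeds $\log6$.
\end{implication}
\begin{IEEEproof}
  Given $D$, take $V$ as the input alphabet and the pairs $(u,v)$ with
  $u\to v$ as the output alphabet. On input $u$, the first channel
  outputs a uniformly chosen pair whose first entry is $u$. On input
  $v$, the second outputs a uniformly chosen pair whose second entry is
  $v$. Two distinct words $\word{u},\word{v}$ can produce a common
  output exactly when $\word{u}\to\word{v}$ or $\word{v}\to\word{u}$.
  The zero-error capacity is therefore $\log\Sigma(D)$, and Implication
  \ref{imp:undecidable} applies.
\end{IEEEproof}

The \emph{mismatch capacity} of a channel with decoding metric $q$ is
the supremum of the rates achievable with vanishing average error
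probability, when the decoder must choose a codeword $\word{u}$
maximizing $\prod_i q(u_i,v_i)$ for the received word $\word{v}$. Ties
are broken uniformly at random.

\begin{implication}[Mismatch capacity]
  It is undecidable whether the mismatch capacity of a discrete
  memoryless channel exceeds $\log6$. This holds even for identity
  channels and metrics with values in $\{1/2,1\}$.
\end{implication}
\begin{IEEEproof}
  Take the identity channel on $V$, with $q(u,v)=1$ if $u\to v$ and
  $q(u,v)=1/2$ otherwise. Every code for $D$ is decoded without error.

  Conversely, suppose that $\word{v}$ is sent, and that the codeword
  $\word{u}$ of another message has $\word{u}\to\word{v}$. Then both
  have metric $1$, and the error probability is at least $1/2$. If the
  average error probability is at most $1/4$, at least half of the
  messages have no such competitor. Their codewords form a code for
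  $D$. The mismatch capacity is therefore $\log\Sigma(D)$.
\end{IEEEproof}

\section{Conclusion}

We have associated with each network a digraph whose Sperner capacity
tests for linear solvability. A linear solution holds the capacity down
to the number of variables, while a counting obstruction in a power of
the network lifts it above that number. For the six-variable networks
built from a group and a word these are the only possibilities, which
makes Sperner capacity undecidable at the fixed threshold $6$. The
zero-error capacity of compound channels and the mismatch capacity
inherit this property.

The direction of the arcs is used in Lemma \ref{lem:acyclic}. The code
constructed there separates two words in one order at one coordinate,
and in the opposite order at another. A code for an undirected graph
must do both at the same coordinate. A way to arrange this with no loss
of rate would extend the result to Shannon capacity.

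\appendix[Proof of Lemma \ref{lem:diagram}]

The graph is a subdivided van Kampen diagram, which we build one
replacement at a time. A \emph{bar} with letter $a$, from a node $p$ to
a different node $q$, both of colour $3$, consists of a new node $m$ of
colour $2$ and two edges with labels
\begin{equation*}
  \lambda(m,p)=1,\qquad\lambda(m,q)=a .
\end{equation*}
Every bar has its own middle node, so no multiple edges arise.

\begin{IEEEproof}[Proof of Lemma \ref{lem:diagram}]
  Start with two nodes $p_0,p_1$ of colour $3$, and a bar with letter
  $s$ from $p_0$ to $p_1$. Put both of its edges in $Q$. We follow the
  replacements of Lemma \ref{lem:rewrite}, and maintain three
  properties. The set $Q$ is a spanning tree. Property 1) holds for the
  graph built so far. The current word is spelled by a chain of bars
  from $p_0$ to $p_1$ through distinct nodes.

  Consider a replacement using $(a,b,c)\in\Delta$. If it is
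  $c\mapsto ab$, let the bar for $c$ run from $p$ to $r$. Add a new
  node $q$ of colour $3$, a bar with letter $a$ from $p$ to $q$, and a
  bar with letter $b$ from $q$ to $r$. If it is $ab\mapsto c$, let the
  bars for $a$ and $b$ run from $p$ to $q$ and from $q$ to $r$. Add a
  bar with letter $c$ from $p$ to $r$.

  In either case the three bars form a hexagon. Its new part is a path
  whose interior nodes are all new. Put all but one of the edges of
  this path in $Q$.

  Next add a node $o$ of colour $1$, and join it by a spoke to each of
  the six nodes of the hexagon. Put one spoke in $Q$, which is then
  again a spanning tree. Set
  \begin{equation*}
    \lambda(o,p)=1,\qquad\lambda(o,q)=a,\qquad\lambda(o,r)=c .
  \end{equation*}
  Give the spoke to the middle node of each bar the same label as the
  spoke to the node at which that bar starts. The six triangles at $o$
  then have the following labels:
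  \begin{center}
    \begin{tabular}{c|c|c}
      bar & triangle at its start & triangle at its end\\ \hline
      $p$ to $q$ & $(1,1,1)$ & $(1,a,a)$\\
      $q$ to $r$ & $(a,1,a)$ & $(a,b,c)$\\
      $p$ to $r$ & $(1,1,1)$ & $(1,c,c)$
    \end{tabular}
  \end{center}
  All of them lie in $\Delta$. Five edges of the hexagon are old or
  belong to $Q$, and they form a path through its six nodes. Starting
  from the spoke in $Q$ and moving along this path, we obtain all six
  spokes. The remaining triangle gives the sixth edge. So property 1)
  is maintained, and the new word is spelled by a chain of bars through
  distinct nodes.

  After the last replacement there are two different bars from $p_0$ to
  $p_1$: the original one, with letter $s$ and middle node $m$, and one
  with letter $1$ and middle node $m'$. Add a final node $o$ of colour
  $1$, and join it to $m,p_0,m',p_1$ by spokes with label $1$. Put the
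  spoke to $m$ in $Q$. The triangles $(o,m,p_0)$, $(o,m',p_0)$ and
  $(o,m',p_1)$ have label $(1,1,1)$, and give the other three spokes in
  turn. This proves 1). The triangle $(o,m,p_1)$ has label $(1,s,1)$,
  which proves 2).
\end{IEEEproof}

\end{document}
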